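\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}

\def\C{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}

\begin{document}
\thispagestyle{empty}
\title{Cyclic quadrilaterals and loops near smooth Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cyclic quadrilateral $Q$ inscribes in every continuous loop whose uniform distance from a smooth Jordan curve is at most a fixed fraction of the reach of that curve.
The fraction is explicit and depends only on $Q$, and the loop need not be simple or regular in any sense.
In particular, $Q$ inscribes in every Jordan curve that is sufficiently flat at a single scale.
The proof uses a commutator of symplectomorphisms to splice together two Lagrangian tori.
\end{abstract}

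\maketitle

A {\em copy} of a quadrilateral $Q\subset\C$ is its image under an orientation-preserving similarity, and $Q$ {\em inscribes} in a subset of $\C$ that contains the vertices of a copy.
Suppose that $Q$ is {\em cyclic}, meaning that its vertices lie on a circle.
Let $\kappa(Q)$ be the least distance from a vertex to a line through two other vertices, divided by the diameter of $Q$.
The {\em reach} of a smooth Jordan curve is the largest $R$ for which the normal exponential map is an embedding on the vectors of length less than $R$.
Greene and Lobb proved that $Q$ inscribes in every smooth Jordan curve \cite{GL}.
We show that it inscribes in every loop within a definite distance of one:

\begin{thm*}
Let $Q$ be a cyclic quadrilateral with $\kappa=\kappa(Q)$, and let $\gamma:S^1\to\C$ be a continuous injective parametrization of a smooth Jordan curve of reach $R$.
If $\beta:S^1\to\C$ is any continuous map with
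\[
|\beta(u)-\gamma(u)|\le 10^{-6}\kappa^4R\quad\text{for all }u\in S^1,
\]
then $\beta(S^1)$ contains the vertices of a copy of $Q$ of diameter at least $\kappa R/8$.
\end{thm*}

\noindent
The case $\beta=\gamma$ is the theorem of \cite{GL}.
A transverse inscription in $\gamma$ survives sufficiently small perturbations for topological reasons.
However, the inscriptions in $\gamma$ may all be degenerate, as they are in a circle.
The bound above involves neither their transversality nor the length of $\gamma$.
It yields a criterion that makes no mention of a smooth curve:

\begin{cor*}
For every cyclic quadrilateral $Q$ there is a constant $c>0$ with the following property.
Let $\beta$ be a Jordan curve.
Suppose that for a single value $r$ with $0<r\le\operatorname{diam}(\beta)/10$, any two points of $\beta$ at distance at most $r$ bound an arc of $\beta$ that stays within $cr$ of the segment joining them.
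Then $Q$ inscribes in $\beta$, and in every loop at uniform distance at most $cr$ from $\beta$.
\end{cor*}

\noindent
A regular $C^1$ Jordan curve satisfies the hypothesis for all small $r$.
Every such curve therefore lies in the $C^0$-interior of the set of loops in which $Q$ inscribes.

Some bound on $|\beta-\gamma|$ is needed in the Theorem, because a cyclic quadrilateral that is not an isosceles trapezoid fails to inscribe in some triangle \cite{pak}.
For isosceles trapezoids, removing the bound would solve the trapezoidal peg problem, and with it the square peg problem.
We do not achieve that, and we have not optimized the factor $10^{-6}\kappa^4$.

\begin{proof}[Outline of the proof]
Suppose that $\beta$ inscribes no large copy of $Q$.
Then neither does a smooth Jordan curve $\alpha$ chosen very near its image, although $\alpha$ may inscribe many tiny copies.
We find a gently sloped graph $\gamma_0$ over $\gamma$ and a $C^0$-small area-preserving map taking $\gamma_0$ to $\alpha$.
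The commutator of this map with a shear produces Lagrangian tori that agree with $\gamma_0\times\gamma_0$ near the diagonal and with $\alpha\times\alpha$ away from it.
A Maslov class argument gives a copy of $Q$ whose diagonals are points of these tori.
This copy cannot be small, because $\gamma_0$ inscribes no small copy.
It cannot have intermediate size, because its vertices lie close to $\gamma$.
Hence it is large, and so it is inscribed in $\alpha$, a contradiction.
\end{proof}

Earlier results for a prescribed quadrilateral other than the square typically constrain the curve at arbitrarily small scales.
Akopyan and Avvakumov treated convex $C^1$ curves \cite{AA}, and Matschke treated convex and piecewise $C^1$ curves with large enough angles \cite{matschke2}.
Asano and Ike proved that every rectangle inscribes in every Liouville regular Jordan curve \cite{AI1}, a class that includes the curves of finite $p$-variation for $p<2$ \cite{AI2,LP}; see \cite{barber} for related work on trapezoids.
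An arbitrary Jordan curve inscribes rectangles of a positive measure of shapes \cite{GLmeasure}, but that result does not prescribe the shape.
The loop $\beta$ in the Theorem may contain a small copy of any arc, including the arcs of \cite{AI2} that are not Liouville regular.
To our knowledge the Theorem is thus new even for rectangles.

The closest precedent is for squares.
By a parity argument, Matschke inscribed a square in every curve near a smooth one, and in every essential loop in an annulus of radii $1$ and $1+\sqrt2$; see \cite{matschke1}.
Parity gives no information for other quadrilaterals.
Unlike the annulus theorem, our proof uses the closeness of parametrizations.
We do not know whether it suffices for $\beta$ to wind once around a thin tube about $\gamma$.

The linear maps and the Maslov class argument below come from \cite{GL}.
The new step is the splicing in Lemma~\ref{lem:splice}.
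It adapts the familiar trick of taking a commutator with a displacing map \cite{EP}.
The area adjustments in Lemma~\ref{lem:straighten} are in the spirit of $C^0$-fragmentation on surfaces \cite{EPP}.

\medskip
\noindent
{\bf Cyclic quadrilaterals.}
Label the vertices of $Q$ as $A,B,C,D$ in counterclockwise order, and write the point where the diagonals cross as
\[
X=(1-s)A+sC=(1-t)B+tD.
\]
The distance $|A-X|$ is at least the distance from $A$ to the line $BD$, and similarly for the other vertices.
Hence $s,t\in[\kappa,1-\kappa]$, and so $\kappa\le1/2$.
In a copy of $Q$ of diameter $\Lambda$, any two vertices are at least $\kappa\Lambda$ apart.
No strip of width less than $\kappa\Lambda$ contains the copy, since the width of a triangle is its least altitude.

For $r\in(0,1)$ and $\theta\in\bR$, define linear automorphisms of $\C^2$ by
\[
F_r(z,w)=\bigl((1-r)z+rw,\ \sqrt{r(1-r)}\,(z-w)\bigr),\qquad S_\theta(z,w)=(z,e^{i\theta}w).
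\]
The intersecting chords theorem gives $s(1-s)|A-C|^2=t(1-t)|B-D|^2$.
Hence there is an angle $\theta$ for which $(A,B,C,D)$ solves
\begin{equation}\label{eq:Q}
S_\theta F_s(A',C')=F_t(B',D'),
\end{equation}
and $\theta\notin\pi\bZ$ because the diagonals are not parallel.
We fix this angle.
The solutions of \eqref{eq:Q} form a complex $2$-plane, so they are spanned by $(A,B,C,D)$ and $(1,1,1,1)$.
Thus the solutions with $A'\ne C'$ are exactly the copies of $Q$.

Let $\omega$ be the standard symplectic form on $\C^2$, the sum of the area forms of the two factors.
Let $\omega_r$ be their combination with weights $1-r$ and $r$.
The components of $F_r(z,w)$ have squared moduli summing to $(1-r)|z|^2+r|w|^2$.
Therefore $F_r^*\omega=\omega_r$, and clearly $S_\theta^*\omega=\omega$.

\medskip
\noindent
{\bf A gap in the sizes of copies.}
Rescale so that $R=1$, and set
\[
\varepsilon=10^{-6}\kappa^4,\qquad \delta=5\varepsilon,\qquad \eta=\frac{30\delta}{\kappa},\qquad \rho=\frac{500\delta}{\kappa^2}=\frac{\kappa^2}{400}.
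\]
Reparametrize $\gamma$ and $\beta$ together so that $\gamma$ runs counterclockwise by arclength $x\in\bR/\ell\bZ$.
Its curvature $k$ satisfies $|k|\le1$, so $\ell\ge2\pi$.
We write $|x-x'|$ for distance in $\bR/\ell\bZ$.

Let $n=i\gamma'$.
A point $z$ at distance less than $1$ from $\gamma$ is uniquely of the form $\gamma(x)+v\,n(x)$ with $|v|<1$, and $|v|$ is that distance.
The gradient of the coordinate $x$ has length $1/(1-kv)$, which is at most $2$ where $|v|\le1/2$.
Consequently,
\begin{equation}\label{eq:lip}
|x(z)-x(z')|\le2|z-z'|\qquad\text{if } |v(z)|\le1/4\text{ and }|z-z'|\le1/4.
\end{equation}
The area form is $(1-kv)\,dx\wedge dv=dx\wedge dy$, where $y=v-kv^2/2$.
For $|v|\le1/5$, the function $y$ increases with $v$ and satisfies $0.9|v|\le|y|\le1.1|v|$.
We use the coordinates $(x,y)$ to identify a neighborhood of $\gamma$, preserving area, with the band $|y|<1/10$ in the cylinder $Y=(\bR/\ell\bZ)\times\bR$.

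\begin{lem}\label{lem:gap}
Consider a copy of $Q$ of diameter $\Lambda\le\kappa/8$.
\begin{enumerate}
\item[(a)] If its vertices lie within $\eta$ of $\gamma$, then $\Lambda\le4\eta/\kappa$.
\item[(b)] Its vertices do not all lie on a graph $v=g(x)$ with $\max|g|+\max|g'|<\kappa/8$.
\end{enumerate}
\end{lem}

\begin{proof}
In either case, suppose that the vertices are $z_j=\gamma(x_j)+v_jn(x_j)$ with $|v_j|\le1/4$.
By \eqref{eq:lip}, $|x_j-x_1|\le2\Lambda$.
So each $\gamma(x_j)$ is within $2\Lambda^2$ of the tangent line at $\gamma(x_1)$, and these four points lie in a strip of width $4\Lambda^2\le\kappa\Lambda/2$.

In case (a), the $z_j$ lie in a strip of width $\kappa\Lambda/2+2\eta$.
This width is at least $\kappa\Lambda$, which gives the bound.
In case (b), we have $|(gn)'|<\kappa/8$, so $z_j-g(x_1)n(x_1)$ is at distance less than $\kappa\Lambda/4$ from $\gamma(x_j)$.
The $z_j$ then lie in a strip of width less than $\kappa\Lambda$, which is impossible.
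\end{proof}

\noindent
{\bf Straightening a loop.}
Call a loop in $Y$ {\em straight} if it winds once around $Y$, lies in $|y|<\delta$, and has a lift $(x(u),y(u))$ to $\bR^2$ such that
\[
x(u')>x(u)-\delta\quad\text{whenever }u'\ge u.
\]

\begin{lem}\label{lem:simple}
Every neighborhood of $\beta(S^1)$ contains a straight smooth Jordan curve.
\end{lem}

\begin{proof}
Along $\beta$ we have $|y|\le1.1\varepsilon$, and $|x(u)-u|\le2\varepsilon$ by \eqref{eq:lip}.
Thus $\beta$ is straight, and $x(u')\ge x(u)-4\varepsilon$ for $u'\ge u$.
Both inequalities have room to spare, so we may perturb $\beta$ to a straight smooth immersion with finitely many transverse double points.

A double point corresponds to parameters $u<u'$ at which the lift takes the same value.
They differ by less than a period, since otherwise $x(u')>x(u)+\ell-\delta$.
Delete the subloop between $u$ and $u'$, together with its translates.
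This reduces the number of double points and preserves straightness, because the remaining points keep their order.
Repeat until no double point remains, and then round the corners.
\end{proof}

We need a standard form of Moser's argument.

\begin{lem}\label{lem:moser}
Let $a$ and $a'$ be smooth embedded arcs that cross an open rectangle $K$ between two opposite sides.
Suppose that they coincide near their ends and cut off the same area on a given side.
Then an area-preserving diffeomorphism with compact support in $K$ takes $a$ to $a'$.
\end{lem}

\begin{proof}
By the smooth Schoenflies theorem, a compactly supported diffeomorphism $f$ of $K$ takes $a$ to $a'$.
Let $\Omega$ be the area form.
Then $f^*\Omega-\Omega$ has integral zero on each side of $a$.
Hence it equals $d\sigma$ for a compactly supported $1$-form $\sigma$, and $\int_a\sigma=0$ by Stokes' theorem.
After subtracting the differential of a compactly supported function, we may assume that $\sigma$ vanishes on vectors tangent to $a$.
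The vector field $Z_\tau$ defined by $\iota_{Z_\tau}(\Omega+\tau\,d\sigma)=-\sigma$, for $0\le\tau\le1$, is then tangent to $a$.
Its time-one map $m$ preserves $a$ and satisfies $m^*f^*\Omega=\Omega$, so $f\circ m$ is the required map.
\end{proof}

\begin{lem}\label{lem:straighten}
Let $\alpha$ be a straight smooth Jordan curve.
There exist a smooth graph $\gamma_0=\{v=g(x)\}$ and an area-preserving diffeomorphism $\varphi$ of $Y$ such that
\begin{enumerate}
\item[(a)] $\gamma_0$ lies in $|y|<6\delta$, and $\max|g|+\max|g'|<\kappa/8$;
\item[(b)] $\varphi(\gamma_0)=\alpha$; and
\item[(c)] $\varphi$ is supported in $|y|<6\delta$ and changes the coordinate $x$ by less than $2\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose equally spaced points $x_j\in\bR/\ell\bZ$, with spacing $\rho'\in[\rho/2,\rho]$, such that the vertical lines $x=x_j$ are transverse to $\alpha$.
The boxes $K_j=\{|x-x_j|<3\delta,\ |y|<2\delta\}$ are disjoint.
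We first move $\alpha$ inside these boxes so that it crosses each line only once.

Lift $\alpha$ to $\bR^2$, where it separates an upper region from a lower region.
By straightness, the arc between its first and last visits to the line $x=x_j$ lies in the square $\{|x-x_j|<\delta,\ |y|<\delta\}$.
Let $p$ and $q$ be the highest and lowest points of $\alpha$ on this line.
Both belong to that arc.
Form a path $c_j$ that descends the line to just above $p$, follows $\alpha$ closely on its upper side as far as $q$, crosses $\alpha$ at $q$, and continues down the line.
The vertical rays above $p$ and below $q$ miss $\alpha$, so we can take $c_j$ to be smooth and embedded.
It meets $\alpha$ once, transversely, and it is vertical outside the square.

The part of the square to the left of $c_j$ has area $2\delta^2+m_j$, where $|m_j|<2\delta^2$.
Replace the portion of $c_j$ in $\delta<y<2\delta$ by a graph $x=x_j+b(y)$, where $b$ has compact support, $|b|<3\delta$, and $\int b=-m_j$.
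Now $c_j$ bisects the area of $K_j$.
By Lemma~\ref{lem:moser}, an area-preserving map supported in $K_j$ takes $c_j$ to the line $x=x_j$.
The image of $\alpha$ crosses this line once, transversely.

A Hamiltonian that is supported in $K_j$ and vanishes on the line generates a flow preserving the line.
We apply two such flows.
The first slides the crossing point to $(x_j,0)$.
The second has a Hamiltonian that depends only on $x$ near this point, and it shears the curve onto $y=0$ there.
Let $\varphi_1$ be the composite of all these maps over all $j$.
It is supported in the boxes $K_j$, and $\alpha_1=\varphi_1(\alpha)$ lies in $|y|<2\delta$.

The curve $\alpha_1$ crosses each rectangle $M_j=(x_j,x_{j+1})\times(-6\delta,6\delta)$ in a single arc, which agrees with $y=0$ near its ends.
The area of $M_j$ below this arc differs from half the area of $M_j$ by less than $2\delta\rho'$.
Choose a smooth function $b_j$ with values in $[0,1]$ and compact support in $(x_j,x_{j+1})$, equal to $1$ on the middle half of the interval, and with $|b_j'|\le5/\rho'$.
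For $\nu=\pm5\delta$, the integral of $y\,dx$ along the graph $v=\nu b_j(x)$ has the sign of $\nu$.
Its absolute value is at least $0.9\cdot5\delta\cdot\rho'/2>2\delta\rho'$.
By the intermediate value theorem, there is a value $|\nu_j|<5\delta$ for which the graph cuts off the same area in $M_j$ as $\alpha_1$ does.

Set $g=\sum_j\nu_jb_j$.
Then $|g|<5\delta$ and $|g'|\le50\delta/\rho=\kappa^2/10\le\kappa/20$, which gives (a).
Lemma~\ref{lem:moser} provides an area-preserving map $\varphi_2$, supported in the rectangles $M_j$, with $\varphi_2(\gamma_0)=\alpha_1$.
The map $\varphi=\varphi_1^{-1}\varphi_2$ satisfies (b).
It changes $x$ by less than $6\delta+\rho$, so it also satisfies (c).
\end{proof}

\noindent
{\bf A spliced Lagrangian torus.}
Fix $\alpha$, $\gamma_0$, and $\varphi$ as in Lemma~\ref{lem:straighten}.
In coordinates on $Y\times Y$, we have
\[
\omega_r=(1-r)\,dx_1\wedge dy_1+r\,dx_2\wedge dy_2.
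\]
We have no control over the derivatives of $\varphi$, nor over any Hamiltonian generating it.
The following construction requires neither.

\begin{lem}\label{lem:splice}
For each $r\in[\kappa,1-\kappa]$, there is an embedded Lagrangian torus $L_r$ in $(\C^2,\omega_r)$ with the following properties.
\begin{enumerate}
\item[(a)] Both coordinates of every point of $L_r$ lie within $\eta$ of $\gamma$.
\item[(b)] $L_r$ coincides with $\gamma_0\times\gamma_0$ in the region $|x_1-x_2|\le\rho$.
\item[(c)] Every point of $L_r$ with $|x_1-x_2|\ge14\rho$ belongs to $\alpha\times\alpha$.
\item[(d)] $L_r$ is Lagrangian isotopic to $\gamma_0\times\gamma_0$ by an isotopy that fixes the diagonal circle.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function of $x_1-x_2\in\bR/\ell\bZ$, with values in $[0,1]$, that equals $0$ for $|x_1-x_2|\le5\rho$ and $1$ for $|x_1-x_2|\ge6\rho$.
Put $h=12\delta/\kappa$.
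For $\tau\in[0,1]$, define a diffeomorphism of $Y\times Y$ by
\[
\Psi_\tau(x_1,y_1,x_2,y_2)=\bigl(x_1,\ y_1+\tau rh\chi,\ x_2,\ y_2-\tau(1-r)h\chi\bigr).
\]
It is symplectic, because
\[
\Psi_\tau^*\omega_r-\omega_r=\tau r(1-r)h\,(dx_1-dx_2)\wedge d\chi=0.
\]
The map $\widehat\varphi=\varphi\times\varphi$ is also symplectic, and hence so is the commutator
\[
\Phi_\tau=\widehat\varphi\circ\Psi_\tau\circ\widehat\varphi^{\,-1}\circ\Psi_\tau^{-1}.
\]
Note that $\Phi_0$ is the identity.
Set $L_r=\Phi_1(\gamma_0\times\gamma_0)$.

The maps $\varphi^{\pm1}$ preserve every band $|y|<y_0$ with $y_0\ge6\delta$, and $\Psi_\tau^{\pm1}$ change each $y_i$ by at most $h$.
On $\Phi_\tau(\gamma_0\times\gamma_0)$ we therefore have $|y_i|<6\delta+2h\le27\delta/\kappa$.
So all of these tori lie in the part of $Y\times Y$ that we identified with a subset of $\C^2$.
On them, $|v_i|\le|y_i|/0.9<\eta$.
This proves (a).

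A point with $|x_1-x_2|\le\rho$ is fixed by $\Psi_\tau^{-1}$.
Its image under $\widehat\varphi^{\,-1}$ has $|x_1-x_2|\le5\rho$, so that image is fixed by $\Psi_\tau$.
Hence $\Phi_\tau$ is the identity on the region $|x_1-x_2|\le\rho$, and it preserves the complement of this region.
This proves (b) and (d).

Finally, $\Phi_1$ changes each $x_i$ by less than $4\rho$.
A point as in (c) is therefore $\Phi_1(p)$ for some $p\in\gamma_0\times\gamma_0$ with $|x_1-x_2|\ge6\rho$.
The map $\Psi_1^{-1}$ shifts both $y$-coordinates of $p$ by at least $\kappa h=12\delta$, which takes them out of the band $|y|<6\delta$.
So $\widehat\varphi^{\,-1}$ fixes $\Psi_1^{-1}(p)$, and $\Phi_1(p)=\widehat\varphi(p)\in\alpha\times\alpha$.
\end{proof}

\noindent
{\bf The minimum Maslov number.}
A Lagrangian torus $T\subset\C^2$ carries a Maslov homomorphism $\mu:H_1(T;\bZ)\to\bZ$.
Its value on a loop is the degree of the corresponding loop of tangent planes in the Lagrangian Grassmannian.
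It is unchanged by Lagrangian isotopies and by linear symplectic isomorphisms.
We use the theorem of Polterovich and Viterbo that {\em if $T$ is embedded, then the image of $\mu$ is $2\bZ$} \cite{polterovich,viterbo}.

The next statement is what the argument of Greene and Lobb \cite{GL} establishes.
We include the proof because our tori are not linear images of products.

\begin{prop*}
Let $T_1$ and $T_2$ be embedded Lagrangian tori in $(\C^2,\omega)$.
Suppose that both contain an embedded circle $\Gamma$ of Maslov index $4$, and that $T_pT_1\cap T_pT_2=T_p\Gamma$ for all $p\in\Gamma$.
Then $T_1\cap T_2\ne\Gamma$.
\end{prop*}

\begin{proof}
Assume that $T_1\cap T_2=\Gamma$.
By Po\'zniak's normal form for clean intersections \cite[Proposition~3.4.1]{pozniak}, a neighborhood of $\Gamma$ has Darboux coordinates $(q_1,p_1,q_2,p_2)$, with $q_1$ circle-valued, in which
\[
T_1=\{p_1=p_2=0\}\quad\text{and}\quad T_2=\{p_1=q_2=0\}.
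\]
There $T_1\cup T_2$ is the product of the circle $p_1=0$ with the two axes of the $(q_2,p_2)$-plane.
Resolve the crossing of the axes into two disjoint smooth arcs.
This turns $T_1\cup T_2$ into an embedded Lagrangian surface $T$.
Since $\mu(\Gamma)\ne0$, the complement of $\Gamma$ in each $T_j$ is an annulus.
The surface $T$ joins these two annuli along their ends, respecting the coordinate $q_1$, so it is a torus.

Choose a simple closed curve $\lambda_j\subset T_j$ that meets $\Gamma$ once and agrees near $\Gamma$ with an axis of the slice $q_1=p_1=0$.
The resolution joins $\lambda_1$ and $\lambda_2$ into a single curve $\lambda\subset T$.
Orient $\lambda$, and orient $\lambda_1$ and $\lambda_2$ to match.
Along the two resolving arcs, the tangent line turns through $\pi/2$ and $-\pi/2$ respectively.
These contributions cancel, so $\mu(\lambda)=\mu(\lambda_1)+\mu(\lambda_2)$.

The curves $\Gamma$ and $\lambda_j$ generate $H_1(T_j;\bZ)$, on which $\mu$ has image $2\bZ$.
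As $\mu(\Gamma)=4$, we get $\mu(\lambda_j)\equiv2\pmod4$, and hence $\mu(\lambda)\equiv0\pmod4$.
The group $H_1(T;\bZ)$ is generated by $\lambda$ and a parallel copy of $\Gamma$.
Thus $\mu$ takes values in $4\bZ$ on the embedded torus $T$, contrary to the theorem of Polterovich and Viterbo.
\end{proof}

\begin{proof}[Proof of the Theorem]
Suppose that $\beta(S^1)$ inscribes no copy of $Q$ of diameter at least $\kappa/8$.
By compactness, the same is true of some neighborhood of $\beta(S^1)$.
Choose $\alpha$ in this neighborhood by Lemma~\ref{lem:simple}, and apply Lemmas~\ref{lem:straighten} and~\ref{lem:splice}.
Then
\[
T_1=S_\theta F_s(L_s)\quad\text{and}\quad T_2=F_t(L_t)
\]
are embedded Lagrangian tori in $(\C^2,\omega)$.
Both contain $\Gamma=\gamma_0\times\{0\}$, which is the image of the diagonal circle of $\gamma_0\times\gamma_0$.

Let $z\in\gamma_0$, and let $E\subset\C$ be the real line of tangent vectors to $\gamma_0$ at $z$.
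By Lemma~\ref{lem:splice}(b), the tangent planes of $T_1$ and $T_2$ at $(z,0)$ are $E\times e^{i\theta}E$ and $E\times E$.
They meet in $E\times\{0\}$, because $\theta\notin\pi\bZ$.
Each factor circle of $\gamma_0\times\gamma_0$ has Maslov index $2$, so the diagonal circle has index $4$.
By Lemma~\ref{lem:splice}(d), $\Gamma$ has index $4$ in both $T_1$ and $T_2$.

The Proposition now gives a point of $T_1\cap T_2$ outside $\Gamma$.
It corresponds to a solution of \eqref{eq:Q} with $(A',C')\in L_s$ and $(B',D')\in L_t$.
If $A'=C'$, then $A'\in\gamma_0$ by Lemma~\ref{lem:splice}(b), and the point would lie on $\Gamma$.
Hence $A'B'C'D'$ is a copy of $Q$.
Its vertices lie within $\eta$ of $\gamma$.
Let $\Lambda$ be its diameter.

Suppose that $\Lambda\le\kappa/8$.
Lemma~\ref{lem:gap}(a) gives $\Lambda\le120\delta/\kappa^2<\rho/2$.
By \eqref{eq:lip}, the $x$-coordinates of the vertices are within $\rho$ of one another.
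By Lemma~\ref{lem:splice}(b), all four vertices lie on $\gamma_0$, which contradicts Lemma~\ref{lem:gap}(b).

Therefore $\Lambda>\kappa/8$, and both diagonals have length at least $\kappa^2/8=50\rho$.
The $x$-coordinates of the ends of each diagonal are then at least $50\rho-2\eta>14\rho$ apart.
By Lemma~\ref{lem:splice}(c), all four vertices lie on $\alpha$.
This contradicts the choice of $\alpha$.
\end{proof}

\noindent
{\bf Flatness at a single scale.}
It remains to construct a smooth comparison curve from the hypothesis of the Corollary.

\begin{proof}[Proof of the Corollary]
Rescale so that $r=10$, and put $e=10c$, which we take to be small.
The constants implied by $O(e)$ are absolute.
Call an arc of $\beta$ {\em short} if it stays within $e$ of its chord.
Two points at distance at most $10$ bound a short arc.
Every arc of diameter at most $10$ is short, since otherwise its complementary arc would be short and $\beta$ would have diameter less than $100$.

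Choose a maximal subset $P\subset\beta$ whose points are at mutual distance at least $1$.
List them in cyclic order as $p_1,\dots,p_N$, and let $\beta_i$ be the arc between the consecutive points $p_i$ and $p_{i+1}$.
A point $z\in\beta_i$ lies within $1$ of a point of $P$, and a short arc joining them contains $p_i$ or $p_{i+1}$.
So $z$ is within $1+2e$ of $p_i$ or $p_{i+1}$.
As $\beta_i$ is connected, we obtain $1\le|p_i-p_{i+1}|\le3$ and $\operatorname{diam}\beta_i\le5$.
Thus $\beta_{i-1}\cup\beta_i$ and all of its subarcs are short.

It follows that the closed polygon $p_1\cdots p_N$ turns through an angle $O(e)$ at each vertex.
Moreover, if $z$ precedes $z'$ on $\beta_i$, then $z$ is within $e$ of the segment $[p_i,z']$.
So the projection of $\beta_i$ to the line $p_ip_{i+1}$ backtracks by at most $2e$.
Hence there is a homeomorphism from $\beta_i$ to the edge $[p_i,p_{i+1}]$ that moves points by $O(e)$.
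Parametrize the polygon by these homeomorphisms, and round each corner at scale $1/3$.
The result is a smooth closed curve $\gamma$ with curvature $O(e)$ and with $|\beta-\gamma|=O(e)$.

We claim that $\gamma$ is embedded and has reach at least $1$.
Suppose that normal vectors of length less than $1$ at two distinct parameters $u$ and $u'$ have the same endpoint.
Then $|\beta(u)-\beta(u')|\le3$.
A short arc between these two points contains at most four points of $P$.
So $u$ and $u'$ bound an arc of $\gamma$ of length at most $20$.
Along such an arc, the map $(x,v)\mapsto\gamma(x)+v\,n(x)$, $|v|<1$, is $O(e)$-close in $C^1$ to an isometric embedding of a rectangle.
It is therefore injective, a contradiction.
The curvature bound shows that the normal exponential map is also an immersion for $|v|<1$, which proves the claim.

Every loop within $cr=e$ of $\beta$ is within $O(e)$ of $\gamma$.
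The Theorem applies to it once $c$ is a sufficiently small absolute multiple of $\kappa^4$.
\end{proof}

\end{document}
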